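\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathbf D}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cora}{Corollary A}
\newtheorem*{corb}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Asymptotics for Hitchin's metric in non-generic directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hitchin's hyper-K\"ahler metric at high energy, with no assumption on the spectral curve. Along a subsequence of any sequence of stable Higgs bundles, the tangent spaces split off, isometrically in the limit, the invariant $L^2$ harmonic forms of finitely many limiting harmonic bundles. In the direction of $m$ times a smooth spectral curve $\Sigma$ we determine the whole limit: in coprime degree, the moduli space converges smoothly, at a polynomial rate, to the moduli space of rank $m$ Higgs bundles on $\Sigma$ with its own Hitchin metric.
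\end{abstract}
\maketitle

\section{Introduction}
Fix a closed Riemann surface $S$ of genus $g_S\geq 2$, write $\K$ for its canonical bundle, and let $\M=\M_S(n,d)$ be the moduli space of stable Higgs bundles $(E,\phi)$ of rank $n$ and degree $d$. By Hitchin \cite{Hi} and Simpson \cite{Si}, each of them carries a Hermitian metric $h$ such that
\begin{equation}\label{hit}
F(h)+[\phi,\phi^*]\ \text{ is a scalar $2$-form.}
\end{equation}
On any Riemann surface, we call such a triple $\E=(E,\phi,h)$ a harmonic bundle. Write $\phi=f\,dz$ and let $\nabla$ be the Chern connection. An $\End(E)$-valued form $\xi=a\,d\bar z+b\,dz$ is harmonic if
\begin{equation}\label{harm}
\nabla_{\bar z}b=[f,a],\qquad \nabla_z a=[f^*,b].
\end{equation}
The tangent space $T_\E\M$ is the space of harmonic forms. Hitchin's metric $g$ and the holomorphic symplectic form $\Omega$ are
$$g(\xi,\xi)=\|\xi\|^2=\int\tr(aa^*+bb^*)\,i\,dz\wedge d\bar z,\qquad \Omega(\xi,\xi')=\int\tr(\xi\wedge\xi').$$
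The metric is hyper-K\"ahler, and it is complete when $n$ and $d$ are coprime.

The conjectures of Gaiotto-Moore-Neitzke \cite{GMN} have prompted much work on $g$ along rays $(E,t\phi)$, $t\to\infty$. In that work the Higgs field has distinct eigenvalues almost everywhere, and the model for $g$ is abelian. Sagman and Smillie \cite{SS} proved asymptotic decoupling for solutions of \eqref{hit} without this hypothesis, and suggested studying $g$ in the remaining directions. We do so here. Theorem A applies to every sequence in $\M$, whether or not it lies on a ray. Theorem B gives a complete answer when the spectral curve is a multiple of a smooth curve. It shows that Hitchin moduli spaces are self-similar at infinity.

\subsection{Conventions}
The letters $C$ and $c$ denote positive constants, independent of the parameter that tends to infinity, whose values may change from line to line. Multiplying $h$ by a positive function affects neither \eqref{hit} nor any structure on $\End(E)$. On $S$ we normalize the scalar form in \eqref{hit} to be $-2\pi i\frac dn\nu$, for a fixed real $2$-form $\nu$ of integral $1$. On a disk we normalize it to be zero. For a section $u$ of $\End(E)$ we put
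$$D''u=\dbar u+[\phi,u],\qquad \DD u=(\nabla u,[\phi,u],[\phi^*,u]).$$
All $L^2$ norms of $1$-forms are conformally invariant.

\subsection{Previous results on Hitchin's metric}
Over smooth spectral curves, $g$ is asymptotic to the semi-flat metric. This was proved in rank $2$ by Mazzeo-Swoboda-Weiss-Witt \cite{MSWW}, and exponential rates were obtained, in increasing generality, by Dumas-Neitzke \cite{DN}, Fredrickson \cite{Fr2} and Mochizuki \cite{Mo2}. He-Horn-Li \cite{HHL} prove an analogous statement in rank $2$ for the restriction of $g$ to certain strata over reduced singular curves. See also \cite{HWX} for the special K\"ahler metric on the rank $2$ Hitchin base near the discriminant.

For general Higgs fields, our starting point is the result below. The critical set of $\phi$ is the finite set on which the number of distinct eigenvalues drops. Over its complement, the distinct eigenvalues form an unramified covering $\hat S$.

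\begin{thm}[Theorem A and Corollary A in \cite{SS}]\label{SSthm}
Let $\phi_n$ be the nilpotent part of $\phi$, and let $h_t$ be a harmonic metric for $t\phi$. Off the critical set, and up to gauge, $(E,t\phi_n,h_t)$ subconverges as $t\to\infty$ to the pushforward of a nilpotent harmonic bundle on $\hat S$.
\end{thm}

\subsection{Asymptotics along arbitrary sequences}
We need limits of this kind for general sequences $\E_j=(E_j,\phi_j,h_j)$ in $\M$, and at all scales. A \emph{scale} is either $S$ itself, or a sequence of blow-ups $\zeta\mapsto z_j+r_j\zeta$ in a chart, with $z_j$ convergent and $r_j\to0$. Suppose that the critical sets, seen at a given scale, converge to a finite set $B$. Put $X=S-B$ or $X=\C-B$ accordingly.

\begin{defn}\label{def}
A \emph{decoupled limit} at this scale is a harmonic bundle $\F=(F,\psi,h)$ on a finite, possibly disconnected, covering $\pi:\hat X\to X$ with the following property. On an exhaustion of $X$ we have $(E_j,\phi_j)=\pi_*(F_j,\lambda_j+\psi_j)$, where $\lambda_j$ is a scalar holomorphic $1$-form, and locally uniformly:
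\begin{enumerate}
\item[(a)] the difference of the values of $\lambda_j$ on any two sheets tends to infinity;
\item[(b)] the summands of $E_j$ given by the sheets become $h_j$-orthogonal, and the orthogonal projections $q_j$ onto them satisfy $\DD q_j\to0$;
\item[(c)] under unitary isomorphisms $(F_j,h_j|_{F_j})\cong(F,h)$, the Chern connections converge to that of $F$, and $\psi_j\to\psi$.
\end{enumerate}
\end{defn}

After passing to a subsequence, there is a decoupled limit at any given scale (Proposition \ref{exist}). Let $\HH(\F)$ be the space of $L^2$ solutions of \eqref{harm} on $\hat X$. Spaces of this kind are the tangent spaces of the moduli spaces of harmonic bundles with singularities \cite{BB}. Let $\mathfrak a(\F)=\{u:\DD u=0\}$ be the endomorphism algebra of $\F$, and let
$$V(\F)=\{\eta\in\HH(\F): [u,\eta]=0\text{ for all }u\in\mathfrak a(\F)\}$$
be the space of invariant harmonic forms. We call $\F$ irreducible if $\mathfrak a(\F)$ consists of the locally constant scalars. In that case $V(\F)=\HH(\F)$. All of these are quaternionic vector spaces.

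\begin{thma}
Let $\E_j$ be any sequence in $\M$. After passing to a subsequence, there are finitely many decoupled limits $\F_0,\dots,\F_N$, with $\F_0$ at the scale $S$, and quaternionic linear maps
$$\iota_j:V(\F_0)\oplus\dots\oplus V(\F_N)\to T_{\E_j}\M$$
with finite dimensional domain, such that the following hold.
\begin{enumerate}
\item The pullbacks $\iota_j^*g$ converge to the direct sum of the $L^2$ metrics. For $\eta\in V(\F_v)$, the forms $\iota_j\eta$ converge to $\eta$ in $L^2_{\mathrm{loc}}$ at the scale of $\F_v$.
\item Let $\xi_j$ be bounded tangent vectors orthogonal to the image of $\iota_j$, and let $\F$ be a decoupled limit of any subsequence, at any scale. Then $\xi_j$ subconverges in $L^2_{\mathrm{loc}}$ to an element of $\HH(\F)$ orthogonal to $V(\F)$. If $\F$ is irreducible, the limit is zero.
\end{enumerate}
\end{thma}

So every infinitesimal deformation of an irreducible limit is realized in $\M$, at no extra cost in length, however complicated the Higgs bundles are near their critical sets.

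\begin{cora}
Let $(E,\phi)$ be any stable Higgs bundle, and let $\F$ be a limit from Theorem \ref{SSthm} along $t_j\to\infty$. Then $V(\F)$ embeds in $T_{(E,t_j\phi)}\M$, isometrically in the limit. If $\F$ is irreducible, the unit vectors in the orthogonal complement concentrate all of their mass at the critical set.
\end{cora}

When the spectral curve is reduced, $\F$ has rank $1$, and $V(\F)$ is the first cohomology of the normalized curve with its Hodge metric.

The usual way to produce harmonic forms is to correct approximate ones using a lower bound for the Laplacian on $\End(E)$. We do not have a uniform bound of that kind for general sequences. We work instead with the eigenvalues of self-adjoint endomorphisms, and we use no local model at the critical set.

\begin{remark}
Theorem A does not supply a model for the metric on the orthogonal complement of the image of $\iota_j$. By (2), the mass of a vector in that complement is either carried by non-invariant forms of reducible limits, or escapes from every scale.
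\end{remark}

\subsection{Multiple spectral curves}\label{multiple}
Now assume $\gcd(n,d)=1$ and $n=mk$ with $k\geq2$. Let $\Sigma\subset T^*S$ be a smooth spectral curve of degree $k$ over $S$. Let $r_\Sigma$ be the largest ramification index of $\Sigma\to S$, and put $d'=d+mk(k-1)(g_S-1)$.

\begin{thmb}[Self-similarity]
There is a holomorphic submersion $\epsilon:\mathfrak M\to\C$, with identifications
$$\mathfrak M_0=\M_\Sigma(m,d')\quad\text{and}\quad\mathfrak M_{1/t}=\M_S(n,d)\ \text{ for }t>0,$$
under which the spectral curves of the points in a compact subset of $\mathfrak M$, scaled by $1/t$, converge to $m\Sigma$. Let $g_\epsilon$ and $\Omega_\epsilon$ be Hitchin's metric and symplectic form on $\mathfrak M_\epsilon$. In any local holomorphic trivialization of the submersion, for all $\ell$ and all $\alpha<1/(r_\Sigma+1)$, we have on compact sets
$$|g_{1/t}-g_0|_{C^\ell}+|\Omega_{1/t}-\Omega_0|_{C^\ell}\leq Ct^{-\alpha}.$$
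\end{thmb}

\begin{corb}
Let $\E_t\in\M$ be any points with spectral curve $m\cdot(t\Sigma)$. As $t\to\infty$, the pointed hyper-K\"ahler manifolds $(\M_S(n,d),\E_t)$ subconverge in the smooth Cheeger-Gromov sense to $\M_\Sigma(m,d')$, pointed in its nilpotent cone. Along a ray, no subsequence is needed.
\end{corb}

For $m=1$ the limit is the flat manifold $T^*\mathrm{Jac}(\Sigma)$, as the semi-flat picture predicts. For $m\geq2$ it is not flat, since it contains rational curves. Its own ends again contain Hitchin moduli spaces, over the spectral curves of $\Sigma$. The family $\mathfrak M$ is the analogue for $T^*S$ of the degeneration of Donagi-Ein-Lazarsfeld \cite{DEL}. The content of Theorem B is the convergence of the metrics.

\subsection{Outline of paper}
Section 2 collects facts on harmonic forms and the estimates that we quote. Section 3 constructs decoupled limits, and section 4 proves Theorem A. In section 5 we construct $\mathfrak M$ and describe its Higgs bundles near the ramification points. Theorem B is proved in section 6. The last two sections do not depend on sections 3 and 4.

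\section{Preliminaries}

\subsection{Harmonic forms}\label{forms}
The antilinear isometry $J(a,b)=(b^*,-a^*)$ preserves \eqref{harm}, and together with multiplication by $i$ it defines the quaternionic structure. We have
\begin{equation}\label{wirt}
|\Omega(\xi,\xi')|\leq\|\xi\|\,\|\xi'\|,\qquad |\Omega(\xi,J\xi)|=\|\xi\|^2.
\end{equation}
Integrating by parts, a harmonic form is orthogonal to $D''u$ whenever $u$ has compact support. If $u$ is self-adjoint, then $|\DD u|^2=2|D''u|^2$ pointwise.

On a closed surface we use two standard consequences of the hyper-K\"ahler quotient construction \cite[section 6]{Hi}. First, every $L^2$ form $\beta$ orthogonal to the harmonic forms can be written
\begin{equation}\label{hodge}
\beta=D''u_0+iD''u_1+JD''u_2+iJD''u_3,\qquad \|\beta\|^2=\sum_l\|D''u_l\|^2,
\end{equation}
with self-adjoint $u_l\in W^{1,2}$. Second, $T_\E\M$ is the first cohomology of $D''$. The harmonic form is the shortest cocycle in its class, and $\Omega$ can be evaluated on arbitrary cocycles.

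\subsection{Functions of self-adjoint endomorphisms}\label{calc}
Let $u$ be a self-adjoint section of $\End(E)$ of class $W^{1,2}_{\mathrm{loc}}$, with eigenvalues $\mu_1\leq\dots\leq\mu_n$. Then $|d\mu_l|\leq|\nabla u|$. For a smooth Lipschitz function $\varphi$ on $\mathbb R$, the Daleckii-Krein formula gives, in a unitary eigenbasis at a point,
\begin{equation}\label{DK}
(\DD\varphi(u))_{ll'}=\frac{\varphi(\mu_l)-\varphi(\mu_{l'})}{\mu_l-\mu_{l'}}\,(\DD u)_{ll'}.
\end{equation}
The quotient means $\varphi'(\mu_l)$ when $\mu_l=\mu_{l'}$. In particular $|\DD\varphi(u)|\leq\mathrm{Lip}(\varphi)|\DD u|$.

\subsection{Estimates of Simpson and Mochizuki}

\begin{prop}[Propositions 2.1 and 2.3 in \cite{Mo}]\label{moch}
Consider a harmonic bundle on the unit disk such that the eigenvalues of $f$ are bounded by $M$. On any smaller disk, $|f|\leq C(1+M)$.

Suppose also that $E=\oplus E_I$ is an $f$-invariant holomorphic splitting, with projections $p_I$. Assume that the eigenvalues on $E_I$ lie within $L/100$ of a constant $c_I$, that $|c_I-c_{I'}|\geq L\geq1$ for $I\neq I'$, and that $M\leq AL$. Then $|p_I-p_I^*|\leq Ce^{-cL}$ on any smaller disk. The constants depend only on the rank, the radius and $A$.
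\end{prop}

The next lemma is the elliptic estimate of \cite[section 5]{SS}, rescaled.

\begin{lem}\label{ell}
Let $p$ be a holomorphic section of $\End(E)$ on a disk of radius $\rho$ on which $|F(h)|\leq\rho^{-2}$. At the centre,
$$|\nabla p|\leq C\sup\big(\rho^{-1}|p-p^*|+\rho\,|[F(h),p]|\big).$$
\end{lem}
\begin{proof}
Rescale to $\rho=1$. The section $s=p-p^*$ satisfies $\partial_hs=\nabla p$ and $\dbar\partial_hs=[F(h),p]$. Since the curvature is bounded, there is a frame in which this equation has bounded coefficients \cite[section 5.1]{SS}. Apply the interior $W^{2,4}$ estimate and the embedding $W^{2,4}\subset C^1$.
\end{proof}

Finally, let $h=\tilde h\,u$ be two metrics on a Higgs bundle, with $h$ harmonic. Let $e$ be the error of $\tilde h$ in the normalized equation \eqref{hit}, viewed as a measure with self-adjoint values. By \cite[Lemma 3.1]{Si}, after multiplying $e$ and the Laplacian $\Delta$ by suitable constants,
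\begin{equation}\label{simp}
\begin{gathered}
\Delta\tr u=|(D''u)u^{-1/2}|^2+\tr(ue),\\
\Delta\log\det u=\tr e,\qquad \Delta\log\mu_{\max}(u)\geq-|e|.
\end{gathered}
\end{equation}
Norms are taken with respect to $\tilde h$, and $\mu_{\max}$ is the top eigenvalue. Simpson states the last inequality for $\log\tr u$. Our form follows by applying it to $\mathrm{Sym}^N u$, dividing by $N$ and letting $N\to\infty$.

\section{Decoupling along arbitrary sequences}
The estimates in \cite{Mo} and \cite{SS} assume that all of the eigenvalue gaps are comparable. Along a general sequence they can grow at different rates. In this section we deal with the rates one at a time.

\begin{lem}\label{multi}
Let $(E_j,f_jdz,h_j)$ be harmonic bundles of fixed rank on the unit disk, with $f_j$-invariant holomorphic splittings $E_j=\oplus_{a\in A}F^a_j$. Let $\lambda_j^a$ be holomorphic functions such that the eigenvalues of $f_j-\lambda_j^a$ on $F_j^a$ are uniformly bounded. Assume that, for $a\neq b$,
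$$C^{-1}L_j^{ab}\leq|\lambda^a_j-\lambda^b_j|\leq CL_j^{ab}$$
for constants $L_j^{ab}\to\infty$. Then, along a subsequence and uniformly near $0$:
\begin{enumerate}
\item the restriction of $f_j-\lambda_j^a$ to $F_j^a$ has bounded norm;
\item $|h_j(s,s')|\leq Ce^{-cL_j^{ab}}|s||s'|$ for $s\in F_j^a$, $s'\in F_j^b$ and $a\neq b$;
\item the orthogonal projections $q_j^a$ onto $F_j^a$ satisfy $\DD q_j^a\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
We drop the index $j$. If $p$ is a projection and $q$ is the orthogonal projection with the same image, then differentiating $pq=q$ gives $(1-q)(\DD q)q=(1-q)(\DD p)q$. As $q$ is self-adjoint, it follows that $|\DD q|\leq C|\DD p|$.

We prove (1) and (2) by induction on $|A|$. We may subtract one of the $\lambda^a$ from $f$. The case $|A|=1$ is then the first part of Proposition \ref{moch}.

Otherwise put $L=\max L^{ab}$. Along a subsequence the functions $\lambda^a/L$ converge, and any two limits are either identical or nowhere equal. This divides $A$ into at least two groups $I$. Let $E_I=\oplus_{a\in I}F^a$. On a small disk, Proposition \ref{moch} gives $|f|\leq CL$ and $|p_I-p_I^*|\leq Ce^{-cL}$. Hence $[f^*,p_I]=[f^*,p_I-p_I^*]$ is $O(e^{-cL})$, and so is $[[f,f^*],p_I]=[f,[f^*,p_I]]$. Lemma \ref{ell} with $\rho=c/L$ yields $|\DD p_I|\leq Ce^{-cL}$.

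By the Gauss equation, $h|_{E_I}$ solves \eqref{hit} up to an error $O(e^{-cL})$. On a small disk, let $h_I$ be the harmonic metric on $E_I$ with the same boundary values \cite{Do}, \cite[section 2]{LM}. By \eqref{simp} and the maximum principle, $h_I=(1+O(e^{-cL}))h|_{E_I}$. The induction hypothesis for the metrics $h_I$ now gives (1) and (2) for $h$.

For (3), let $G$ be the Gram matrix of $h$ with respect to the orthogonal sum of the metrics $h|_{F^a}$, and let $f^\dagger$ be the adjoint of $f$ for that sum. By (2), the block $G^{ab}$ is $O(e^{-cL^{ab}})$ for $a\neq b$. The same holds for $G^{-1}$, by the Neumann series and the triangle inequality for the numbers $|\lambda^a-\lambda^b|$. By (1), commutation with $f$ or $f^\dagger$ has norm $O(L^{ab})$ on the $ab$ block, and $O(1)$ on the diagonal blocks. Thus
$$f^*-f^\dagger=G^{-1}[f^\dagger,G]$$
has off-diagonal blocks $O(e^{-cL^{ab}})$ and diagonal blocks $o(1)$. It follows that $[f,f^*]=[f,f^\dagger]+o(1)$, where the first term is bounded and block diagonal. So the curvature is bounded, and the projections $p^a$ of the splitting satisfy $[F(h),p^a]\to0$ and $[f^*,p^a]\to0$. Lemma \ref{ell}, with $\rho$ fixed, gives $\DD p^a\to0$.
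\end{proof}

\begin{prop}\label{exist}
Given a sequence in $\M$ and a scale, some subsequence has a decoupled limit at that scale.
\end{prop}
\begin{proof}
Let $\omega$ be a holomorphic $1$-form on $S$. Consider the local forms $\mu-\omega$, where $\mu$ runs through the differences of eigenvalues of $\phi_j$. The product of those that are not identically zero is a holomorphic section of $\K^l$, with $l\leq n^2$. So they have at most $Q=n^2(2g_S-2)$ zeros in all. Taking $\omega=0$ bounds the size of the critical sets. Along a subsequence they converge, at our scale, to a finite set $B$.

Work on a small disk in $X$, and choose $\omega$ to be non-zero near its image in $S$. Let $\mu_j$ be a difference of distinct eigenvalues. The function $\mu_j/\omega$ has no zeros, and unless it is constant it takes each value at most $Q$ times. Normalize it to equal $1$ at the centre. Its $(Q+1)$-st root then omits $0$ and some $(Q+1)$-st root of unity. By the theorems of Montel and Hurwitz, $\sup|\mu_j|\leq C\inf|\mu_j|$ on any smaller disk.

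The surface $X$ has finitely many coverings of degree at most $n$, so we may assume that the covering defined by the distinct eigenvalues, with their multiplicities, is independent of $j$. By the last paragraph, we may also assume that each difference of eigenvalues is either locally bounded or tends to infinity locally uniformly. Identify two sheets when their difference is bounded, and let $\hat X$ be the resulting covering. Let $F_j$ be the corresponding sum of generalized eigenspaces, and let $\lambda_j$ be the mean eigenvalue on $F_j$.

Condition (a) holds by construction, and Lemma \ref{multi} gives (b). By the same lemma and the Gauss equation, $\psi_j$ and the curvature of $F_j$ are locally bounded, and the error in \eqref{hit} tends to zero. By Uhlenbeck compactness \cite{Uh} on an exhaustion, the connections and Higgs fields subconverge modulo unitary gauge, weakly in $W^{1,4}_{\mathrm{loc}}$ and hence locally uniformly. The limit solves \eqref{hit}, so it is smooth in a suitable gauge. This is (c).
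\end{proof}

\section{Asymptotics of harmonic forms}
Here we prove Theorem A. Until the last subsection, we fix a decoupled limit $\F$. Choose an exhaustion $X_j$ of $X$ that grows so slowly that the convergence in Definition \ref{def} is uniform on $X_j$. For an $\End(E_j)$-valued $1$-form $\xi$ on $S$, let $R_j\xi$ be the $\End(F)$-valued form on $\hat X$ that equals $q_j\xi q_j$ over $X_j$ and vanishes elsewhere. The adjoint $R_j^*$ takes the sum over the sheets and extends by zero. Both operators are quaternionic linear. By (b),
\begin{equation}\label{R}
\|R_j\|\leq1+o(1),\qquad \|R_j^*\eta\|\to\|\eta\|\quad\text{for all }\eta\in L^2.
\end{equation}

\subsection{Compactness}

\begin{prop}\label{cpt}
Let $\xi_j\in T_{\E_j}\M$ be bounded. Then the blocks of $\xi_j$ between distinct sheets tend to zero in $L^2_{\mathrm{loc}}(X)$, and $R_j\xi_j$ subconverges in $L^2_{\mathrm{loc}}(\hat X)$ to an element of $\HH(\F)$.
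\end{prop}
\begin{proof}
Over a disk, write $E_j$ as the direct sum of its sheets. The Higgs field is block diagonal. By (b), the connection and the adjoint of the Higgs field differ by $o(1)$ from the direct sums of those on $F_j$. Let $(a,b)$ be one block of $\xi_j$, and let $\mu\,dz$ be the difference of the values of $\lambda_j$ on the two sheets involved. Then \eqref{harm} gives
$$\nabla_{\bar z}b=\mu a+O(|\xi_j|),\qquad\nabla_za=\bar\mu b+O(|\xi_j|).$$
If the sheets are distinct, then since $\mu$ is holomorphic,
$$\partial_{\bar z}\big(\mu^{-1}\tr(ba^*)\big)=|a|^2+|b|^2+O(|\mu|^{-1}|\xi_j|^2).$$
Integrating against a cutoff function and using (a) shows that the block tends to zero in $L^2_{\mathrm{loc}}$.

For a diagonal block we have $\mu=0$, so the block is bounded in $W^{1,2}_{\mathrm{loc}}$ and subconverges in $L^2_{\mathrm{loc}}$. By (b) and (c), the limit solves \eqref{harm} for $\F$. The diagonal blocks differ from $R_j\xi_j$ by $o(1)|\xi_j|$, and the limit is in $L^2$ by \eqref{R}.
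\end{proof}

\subsection{Limits of gauge directions}
The main step toward Theorem A is to show that infinitesimal gauge transformations cannot converge to a non-zero invariant harmonic form. The difficulty is that we control only their derivatives.

\begin{prop}\label{key}
Let $u_j$ be self-adjoint sections of $\End(E_j)$ with $\|D''u_j\|\leq1$. Any weak $L^2$ limit $\beta$ of $R_jD''u_j$ is orthogonal to $V(\F)$.
\end{prop}
\begin{proof}
We pass to subsequences freely.

\emph{Step 1: restriction to $F_j$.} In the holomorphic splitting, commutation with $\phi_j$ acts on each off-diagonal block as a scalar that tends to infinity, plus a bounded operator. So the off-diagonal blocks of $u_j$ are $o(1)|[\phi_j,u_j]|$, locally uniformly. The same then holds for $(1-q_j)u_jq_j$, and for its adjoint.

Let $\hat u_j=q_ju_jq_j$, a self-adjoint section of $\End(F)$. Let $\DD_j$ and $D''_j$ be the operators of $(F_j,\psi_j)$. By the Leibniz rule,
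$$|\DD_j\hat u_j-q_j(\DD u_j)q_j|\leq C|\DD q_j|\,|(1-q_j)u_jq_j|\leq o(1)|\DD u_j|.$$
Thus $D_j''\hat u_j\to\beta$ weakly in $L^2_{\mathrm{loc}}$. Also $\limsup\|\DD_j\hat u_j\|_{L^2(K)}\leq C$ for compact sets $K$, with $C$ independent of $K$.

\emph{Step 2: removing the large eigenvalues.} Work on one component of $\hat X$. By section \ref{calc} and the Poincar\'e inequality, each ordered eigenvalue of $\hat u_j$, minus its mean over a fixed disk, is bounded in $L^2_{\mathrm{loc}}$. Group together the means that stay at bounded distance. We obtain real numbers $c_j^1,\dots,c_j^s$ and $L_j\to\infty$ such that the $c_j^a$ are at least $4L_j$ apart, and each eigenvalue differs from one of them by a function bounded in $L^2_{\mathrm{loc}}$. Let $G_j$ be the set on which all of these differences are smaller than $L_j$ in absolute value. In any compact set, the measure of the complement of $G_j$ tends to zero.

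Choose smooth functions $\chi_j^a:\mathbb R\to[0,1]$ that equal $1$ within $L_j$ of $c_j^a$, vanish at distance $2L_j$ or more, and are $2/L_j$-Lipschitz. Put
$$\varphi_j(x)=\sum_a\chi_j^a(x)(x-c_j^a),\qquad v_j=\varphi_j(\hat u_j),\qquad P_j^a=\chi_j^a(\hat u_j).$$
The function $\varphi_j$ is $5$-Lipschitz, and $|\varphi_j(x)|\leq\min_a|x-c_j^a|$. By \eqref{DK} and (c), $v_j$ is bounded in $W^{1,2}_{\mathrm{loc}}$. It converges weakly to a self-adjoint section $v$, with $\DD v$ square integrable on the whole component. The $P_j^a$ are bounded, and $\DD_jP_j^a\to0$ in $L^2_{\mathrm{loc}}$ by \eqref{DK}. So they converge almost everywhere to elements $P^a\in\mathfrak a(\F)$. These are mutually orthogonal projections with sum $1$, because the $P_j^a$ are such on $G_j$.

On $G_j$, the quotient in \eqref{DK} for $\varphi_j$ equals $1$ whenever the two eigenvalues lie in the same group. Hence
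$$P_j^a\,D_j''(\hat u_j-v_j)\,P_j^a=0\quad\text{on }G_j.$$
The outer factors and the indicator function of $G_j$ converge boundedly almost everywhere, and the middle factor converges weakly. Therefore $P^a(\beta-D''v)P^a=0$. Any $\eta\in V(\F)$ satisfies $\eta=\sum_aP^a\eta P^a$, and so $\langle\beta,\eta\rangle=\langle D''v,\eta\rangle$ on this component.

\emph{Step 3: integration by parts.} Put $v_T=T\tanh(v/T)$. By \eqref{DK} and dominated convergence, $D''v_T\to D''v$ in $L^2$ as $T\to\infty$. Our component is a closed surface minus a finite set. It therefore carries compactly supported logarithmic cutoff functions $\chi$ increasing to $1$, with $\|d\chi\|\to0$. Since $v_T$ is bounded, $D''(\chi v_T)\to D''v_T$ in $L^2$. Each $D''(\chi v_T)$ is orthogonal to $\eta$, and hence so is $D''v$.
\end{proof}

For $\eta\in V(\F)$, define $\iota_j\eta$ to be the orthogonal projection of $R_j^*\eta$ to $T_{\E_j}\M$. The map $\iota_j$ is quaternionic linear.

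\begin{prop}\label{lift}
For all $\eta\in V(\F)$ we have $\|\iota_j\eta-R_j^*\eta\|\to0$.
\end{prop}
\begin{proof}
The forms $\beta_j=R_j^*\eta-\iota_j\eta$ are bounded and orthogonal to the harmonic forms. Decompose them as in \eqref{hodge}. As $V(\F)$ is preserved by $i$ and $J$, Proposition \ref{key} shows that every weak limit of $R_j\beta_j$ is orthogonal to $\eta$. Hence
$$\|\beta_j\|^2=\langle\beta_j,R_j^*\eta\rangle=\langle R_j\beta_j,\eta\rangle\to0.\qedhere$$
\end{proof}

\subsection{Proof of Theorem A}
Call two scales distinct if exactly one of them is $S$, or if both are blow-ups and
$$r_j/r_j'+r_j'/r_j+\mathrm{dist}(z_j,z_j')/r_j\to\infty.$$
Along a subsequence, two blow-ups are either distinct or differ by maps that converge to an affine map. In the second case we identify them. They have the same decoupled limits up to a twist of rank $1$, which does not affect $\End(F)$, because (a) and (c) determine the summands $F_j$.

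\begin{proof}[Proof of Theorem A]
Let $\F_0,\dots,\F_N$ be decoupled limits at distinct scales, and let $\iota_j$ be the sum of the maps defined above. For $\eta\in V(\F_v)$, the measure $|R_j^*\eta|^2$, seen at the scale of $\F_v$, converges in total variation to a finite measure without atoms. So forms $R_j^*\eta$ from distinct scales are asymptotically orthogonal. By \eqref{R} and Proposition \ref{lift}, statement (1) holds on every finite dimensional subspace of $\oplus_vV(\F_v)$. In particular
$$\sum_v\dim V(\F_v)\leq\dim\M,$$
and (1) holds on the whole space.

Start with a limit $\F_0$ at the scale $S$, given by Proposition \ref{exist}. If some subsequence has a decoupled limit $\F$ with $V(\F)\neq0$, at a scale distinct from those already chosen, pass to that subsequence and add $\F$ to the list. By the dimension bound, this process stops.

Now let $\xi_j$ and $\F$ be as in (2). Proposition \ref{cpt} gives a limit in $\HH(\F)$. If $V(\F)=0$, there is nothing more to prove. Otherwise, since the process has stopped, $\F$ is one of the $\F_v$ along a subsequence. For $\eta\in V(\F_v)$ we have $\langle R_j\xi_j,\eta\rangle=\langle\xi_j,\iota_j\eta\rangle=0$, so the limit is orthogonal to $\eta$.
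\end{proof}

By Lemma \ref{multi}, a limit from Theorem \ref{SSthm} is a decoupled limit at the scale $S$. Corollary A therefore follows from Propositions \ref{cpt} and \ref{lift} in the same way.

\section{Degeneration to the spectral curve}
From now on we use the assumptions of section \ref{multiple}. Write $\Sigma=\{P(x)=0\}$, where $x\in\K$ and $P$ is monic of degree $k$. Let $\pi:\Sigma\to S$ be the projection, and let $\lambda$ be the tautological form. The curve $\Sigma$ is connected, of genus $1+k^2(g_S-1)$. The moduli spaces $\M_S(n,d)$ and $\M_\Sigma(m,d')$ are smooth \cite{Ni} and connected \cite{GO}, and they have the same dimension $D=2+2n^2(g_S-1)$.

\subsection{The family of moduli spaces}
In the total space of $\K\oplus\K^k$, consider the surfaces
$$Z_\epsilon=\{(x,x'):P(x)=\epsilon x'\},\qquad\epsilon\in\C.$$
For $\epsilon\neq0$ we have $Z_\epsilon\cong T^*S$. Since $\Sigma$ is smooth, the divisor of $P'(\lambda)$ is the ramification divisor of $\pi$, so $x'\mapsto x'/P'(\lambda)$ identifies $Z_0$ with $T^*\Sigma$.

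Pushing forward to $S$, a pure one-dimensional sheaf on $Z_\epsilon$ with compact support is the same as a vector bundle $E$ with commuting fields
$$\theta\in H^0(\End(E)\otimes\K),\quad\theta'\in H^0(\End(E)\otimes\K^k),\qquad P(\theta)=\epsilon\theta'.$$
Let $\mathfrak M\to\C$ be the relative moduli space of stable such sheaves, with $E$ of rank $n$ and degree $d$. It is open in Simpson's moduli space of semistable sheaves on the projective closure of the family \cite[Theorem 1.21]{Si2}. That space is projective over $\C$, its formation commutes with base change, and universal families exist locally on its stable locus.

For $\epsilon=1/t$, we identify $\mathfrak M_\epsilon$ with $\M_S(n,d)$ by setting $\phi=t\theta$. For $\epsilon=0$, a sheaf on $T^*\Sigma$ is a Higgs bundle $(F,\psi)$ on $\Sigma$, with $E=\pi_*F$. Comparing Euler characteristics gives $\mathfrak M_0=\M_\Sigma(m,d')$. On $\mathfrak M_0$ the characteristic polynomial of $\theta$ is $P^m$, which proves the assertion on spectral curves in Theorem B.

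\begin{lem}
The space $\mathfrak M$ is smooth, and $\epsilon$ is a submersion.
\end{lem}
\begin{proof}
Over $\C^*$ the family is $\M\times\C^*$. A stable bundle on the curve $\Sigma\times\{0\}$, which lies in every $Z_\epsilon$, defines a section of $\mathfrak M\to\C$. So the closure of $\M\times\C^*$ meets $\mathfrak M_0$, necessarily in dimension $D$. As $\mathfrak M_0$ is irreducible of dimension $D$, it lies in that closure. Thus $\mathfrak M$ has dimension $D+1$ at each point of $\mathfrak M_0$. The kernel of $d\epsilon$ on the Zariski tangent space is the tangent space of $\mathfrak M_0$, which has dimension $D$. Both claims follow.
\end{proof}

Fix a chart $U\times\{|\epsilon|<\epsilon_0\}$ of $\mathfrak M$, where $U$ is a ball with coordinate $y$, and a universal family over it. We shrink the chart as needed. All estimates below are uniform in $y$.

Near an unramified point of $\Sigma$, and for small $\epsilon$, let $F_\epsilon$ be the summand of $E$ on which the eigenvalues of $\theta$ are close to $\lambda$. Write $P(x)=(x-\lambda)Q(x)$. On $F_\epsilon$,
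$$\phi=t\lambda+\psi_\epsilon,\qquad\text{where}\quad\psi_\epsilon=\theta'Q(\theta)^{-1}.$$
The pair $(F_\epsilon,\psi_\epsilon)$ is holomorphic in $(y,\epsilon)$, and it equals $(F,\psi)$ at $\epsilon=0$.

\subsection{The ramification points}\label{ram}
Consider a point of $\Sigma$ with ramification index $r\geq2$. Choose a coordinate $z$ centred at its image. Write $x=(c_0+w)dz$, with $c_0$ constant and $w=0$ at the point. After scaling $z$, the curve is given there by a Weierstrass polynomial
$$W(w)=w^r+\sum_{l<r}a_l(z)w^l,\qquad a_l(0)=0,\quad a_0'(0)=-1,$$
and $w$ is a coordinate on $\Sigma$.

On the corresponding local summand of $E$, which has rank $rm$, write $\theta=(c_0+\vartheta)dz$. Choose sections $e_1,\dots,e_m$ of this summand, holomorphic in $(z,y,\epsilon)$, that form a frame of $F$ when $\epsilon=0$. Then the $\vartheta^le_a$, for $0\leq l<r$, form a frame of the summand. Put
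$$\sigma=t^{-1/(r+1)},\qquad\zeta=z/\sigma^r,\qquad\Lambda=(\log t)^2.$$
We call $(\sigma^{-l}\vartheta^le_a)$ the inner frame. Let $\Theta(\zeta)$ be the companion matrix of $\tau^r-\zeta$, that is, multiplication by $\tau$ in the basis $1,\dots,\tau^{r-1}$. We write $O^*(\cdot)$ for a bound that holds up to a power of $\log t$.

\begin{lem}\label{frames}
The following hold for $\epsilon=1/t$ and $t$ large.
\begin{enumerate}
\item For $|\zeta|\leq3\Lambda$, in the inner frame, $\phi=tc_0dz+(\Theta\otimes1+O^*(\sigma))d\zeta$.
\item The bundle $F_\epsilon$ is defined for $|\zeta|\geq\Lambda$, and the projections of the $e_a$ form a frame for it, called the outer frame. In this frame, $\psi_\epsilon-\psi=O(\sigma)dw$.
\item For $\Lambda\leq|\zeta|\leq3\Lambda$, the outer frames on the $r$ sheets are expressed in the inner frame by a matrix $T=T_0\otimes1+O^*(\sigma)$. The columns of $T_0$ are $r^{-1}(1,\tau^{-1},\dots,\tau^{1-r})$, where $\tau^r=\zeta$.
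\end{enumerate}
The same bounds hold for derivatives of the errors in $y$, and in (1) and (3) also for derivatives in $\zeta$.
\end{lem}
\begin{proof}
The relation $P(\theta)=\epsilon\theta'$ says that $W(\vartheta)$ is $\epsilon$ times a holomorphic endomorphism. For $0<s\leq1$ it follows that, in the frame $(s^{-l}\vartheta^le_a)$,
\begin{equation}\label{comp}
s^{-1}\vartheta=C_s\otimes1+O(|\epsilon|s^{-r}),
\end{equation}
where $C_s$ is the companion matrix of $s^{-r}W(s\tau)$.

Take $s=\sigma$. Then $\epsilon s^{-r}=\sigma$, and $C_\sigma=\Theta+O^*(\sigma)$ for $|\zeta|\leq4\Lambda$. Since $t\vartheta\,dz=\sigma^{-1}\vartheta\,d\zeta$, we obtain (1). The columns of $T_0$ are the spectral projections of the first basis vector for $\Theta$, so (3) follows by perturbation.

Next take $s=|z|^{1/r}$, with $|z|$ small. Then $C_s$ is bounded, and its eigenvalues are uniformly separated. By \eqref{comp}, the bundle $F_\epsilon$ and its outer frame are defined for all complex $\epsilon$ with $|\epsilon|\leq c|z|$. In that frame the matrix of $\vartheta-w$ is $O(s)$, is holomorphic in $\epsilon$, and vanishes at $\epsilon=0$. Cauchy's estimates, applied to $\psi_\epsilon=\epsilon^{-1}(\vartheta-w)dz$, give
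$$\psi_\epsilon-\psi=O(|\epsilon|s|z|^{-2})dz=O(|\epsilon/z|)dw.$$
For $|\zeta|\geq\Lambda$ we have $|\epsilon/z|\leq\sigma$, which proves (2). The errors are holomorphic and are bounded on slightly larger domains, so the bounds on derivatives also follow from Cauchy's estimates.
\end{proof}

Let $\Sigma_t\subset\Sigma$ be the complement of the disks $\{|\zeta|<\Lambda\}$, and put $\delta=t^{-1/(r_\Sigma+1)}$. Identify the bundles $F_\epsilon$ with a fixed smooth bundle, smoothly in $(y,\epsilon)$, using the outer frames near the ramification points. We obtain operators $D''_{y,\epsilon}=\dbar_{y,\epsilon}+\psi_{y,\epsilon}$ with
\begin{equation}\label{outer}
D''_{y,1/t}-D''_{y,0}=O(\delta)\quad\text{on }\Sigma_t,
\end{equation}
measured in a smooth metric on $\Sigma$, and likewise for the derivatives in $y$. Near the ramification points the difference has no $(0,1)$ part. Elsewhere it is $O(1/t)$ with all of its derivatives.

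\section{Convergence of the hyper-K\"ahler metrics}
We now prove Theorem B. We first compare the harmonic metric with a glued approximation, following the general scheme of \cite{Mo} and \cite{MSz}. Test forms then bound $g$ from above, and the symplectic form converts this into a bound from below. Throughout, we take $\nu$ to vanish near the branch values of $\pi$.

\subsection{Approximate solutions}
The ramification divisor of $\pi$ has degree $2k(k-1)(g_S-1)$, and $d'/m-k(k-1)(g_S-1)=kd/n$. So we can rescale the harmonic metric of $(F,\psi)$ to a metric $h_F$, singular at the ramification points, for which the scalar form in \eqref{hit} is $-2\pi i\frac dn\pi^*\nu$ and
$$h_F(e_a,e_b)=|z|^{(1-r)/r}H_{ab}(w),$$
with $H$ smooth and positive definite. We may choose $h_F$ to depend continuously on $y$. The outer metric on $E$ is the orthogonal sum of the metrics $h_F$ on the summands $F_\epsilon$.

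Near a ramification point we use the Toda solution of \cite{Mo3}, as in \cite{Fr1}. It is a diagonal harmonic metric $H^{\mathrm{mod}}$ for $\Theta\,d\zeta$ on $\C$, such that
$$H^{\mathrm{mod}}_{ll}=|\zeta|^{(2l+1-r)/r}\big(1+O(e^{-c|\zeta|})\big),\qquad0\leq l<r,$$
at infinity, together with derivatives. The inner metric is $r\sigma^{1-r}H^{\mathrm{mod}}\otimes H(0)$ in the inner frame.

If $T$ were equal to $T_0\otimes1$ and $H$ were constant, the outer metric in the inner frame would be
$$r\sigma^{1-r}\,\mathrm{diag}\big(|\zeta|^{(2l+1-r)/r}\big)\otimes H(0).$$
On $\Lambda\leq|\zeta|\leq2\Lambda$ we have $w=O^*(\sigma)$. By Lemma \ref{frames}(3), the inner and outer metrics agree there up to a relative error $O^*(\sigma)$ in $C^2$. Interpolate between them on this annulus, separately in the summand of each ramification point. The result is a smooth metric $\tilde h$ on $E$.

Let $e$ be the error of $\tilde h$ in \eqref{hit}. In the summand of a ramification point, it is $O^*(\sigma)|d\zeta|^2$ on $|\zeta|\leq2\Lambda$, by Lemma \ref{frames}(1). By \eqref{outer}, the rest of $e$ is bounded by $C\delta$ times the pushforward of a smooth area form on $\Sigma$, and that pushforward has a density in $L^p$ for some $p>1$. Since the Green's function $\mathcal G$ of $S$ has a logarithmic singularity,
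\begin{equation}\label{green}
\kappa:=\sup_{z\in S}\int_S(1+|\mathcal G(z,\cdot)|)\,|e|=O^*(\delta).
\end{equation}

\subsection{Comparison with the harmonic metric}
Fix a metric of unit area on $S$. In this subsection, norms are taken with respect to $\tilde h$.

\begin{lem}\label{poinc}
For large $t$, every self-adjoint $u$ with $\int_S\tr u=0$ satisfies $\|u\|_{L^2}\leq C\|D''u\|$.
\end{lem}
\begin{proof}
If not, there are $t_j\to\infty$, $y_j\to y$ and such sections $u_j$, with $\|u_j\|_{L^2}=1$ and $\|\DD u_j\|\to0$. By the inequalities of Kato and Poincar\'e, $|u_j|\to1$ and $\tr u_j\to0$ in $L^2(S)$.

On a compact set without branch values, $\tilde h$ is block diagonal for large $j$. The off-diagonal blocks of $u_j$ are $O(t_j^{-1})|[\phi,u_j]|$, so they tend to zero. The diagonal blocks subconverge to a bounded holomorphic section $u$ of $\End(F)$, defined off a finite set and commuting with $\psi$. It extends to $\Sigma$, and by stability it is a constant scalar. But $\tr\pi_*u=0$ and $|\pi_*u|=1$, which is a contradiction.
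\end{proof}

\begin{prop}\label{C0}
Up to a constant factor, the harmonic metric of $(E,\phi)$ is $h=(1+O^*(\delta))\tilde h$, uniformly on $S$.
\end{prop}
\begin{proof}
Write $h=\tilde h\,u$, normalized so that $\sup\mu_{\max}(u)=1$. Put $s=\sup|1-u|$, which is at most $\sqrt n$. Integrate the first identity in \eqref{simp}. Since $u\leq1$ and $\int\tr e=0$,
$$\|D''u\|^2\leq\Big|\int_S\tr((u-1)e)\Big|\leq\kappa s.$$
By Lemma \ref{poinc}, $u$ is within $C\sqrt{\kappa s}$ of a constant scalar in $L^2$. By the last part of \eqref{simp} and Green's formula,
$$\int_S(1-\mu_{\max})\leq-\int_S\log\mu_{\max}\leq C\kappa.$$
Together these give $\|1-u\|_{L^1}\leq C(\kappa+\sqrt{\kappa s})$. In particular $|1-u|$ obeys this bound at some point.

By \eqref{simp}, the oscillation of $\log\det u$ is at most $C\kappa$. So $-\log\det u\leq C(\kappa+\sqrt{\kappa s})$ everywhere. The eigenvalues of $u$ lie in $(0,1]$, and hence $s\leq C(\kappa+\sqrt{\kappa s})$. Therefore $s\leq C\kappa$, and we conclude by \eqref{green}.
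\end{proof}

\subsection{Test forms}

\begin{prop}\label{test}
For $g_0$-unit vectors $v,v'\in T_yU$,
$$|v|_{g_{1/t}}\leq1+O^*(\delta),\qquad\Omega_{1/t}(v,v')=\Omega_0(v,v')+O^*(\delta).$$
\end{prop}
\begin{proof}
On $\Sigma$, the harmonic representative of $v$ has the form
$$\xi=\partial_vD''_{y,0}+D''_{y,0}\gamma$$
for a smooth section $\gamma$ of $\End(F)$. We may assume that $\gamma$ vanishes at the ramification points. To arrange this, multiply each frame $(e_a)$ by a holomorphic matrix function on $U$ that is the identity at $y$ and has the appropriate derivative along $v$, and modify the smooth trivialization accordingly. This changes nothing at the point $y$ itself, and all estimates remain uniform.

On $S$, we represent $v$ by differentiating the Higgs bundles in local trivializations. Over $\Sigma_t$ we obtain $\pi_*\partial_vD''_{y,1/t}$. In an inner frame we obtain $\partial_v\phi$, which is $O^*(\sigma)d\zeta$ by Lemma \ref{frames}(1). On the annulus $\Lambda\leq|\zeta|\leq2\Lambda$ the two cocycles differ by $D''((\partial_vT)T^{-1})$. Since $T_0$ does not depend on $y$, the section $(\partial_vT)T^{-1}$ is $O^*(\sigma)$, together with its derivatives in $\zeta$.

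Let $\chi$ be a cutoff function that vanishes on the disks $|\zeta|\leq\Lambda$ and equals $1$ outside the disks $|\zeta|\leq2\Lambda$. Patch the two cocycles using $D''(\chi(\partial_vT)T^{-1})$, and add $D''\pi_*(\chi\gamma)$. We get a global cocycle $\xi_t$ that represents $v$, with the following two properties.
\begin{itemize}
\item Outside the disks $|\zeta|\leq2\Lambda$, it is the pushforward of $\xi+O(\delta)$, by \eqref{outer}.
\item On such a disk, its component in the summand of the ramification point has $L^2$ norm $O^*(\sigma)$. Here we use that $\gamma=O(|w|)=O^*(\sigma)$ on the annulus.
\end{itemize}
The $L^2$ norm of $\xi$ on the corresponding disk of $\Sigma$ is also $O^*(\sigma)$. By conformal invariance and Proposition \ref{C0}, $\|\xi_t\|=1+O^*(\delta)$, and $\Omega(\xi_t,\xi_t')=\Omega(\xi,\xi')+O^*(\delta)$ for the cocycles attached to $v$ and $v'$. Both claims now follow from section \ref{forms}.
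\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}[Proof of Theorem B]
Let $v$ be a $g_0$-unit vector, and let $v'=Jv$ for the quaternionic structure of $\mathfrak M_0$. By \eqref{wirt} and Proposition \ref{test},
$$1-O^*(\delta)\leq|\Omega_{1/t}(v,v')|\leq|v|_{g_{1/t}}|v'|_{g_{1/t}}\leq(1+O^*(\delta))\,|v|_{g_{1/t}}.$$
Together with Proposition \ref{test}, this shows that $g_{1/t}-g_0$ and $\Omega_{1/t}-\Omega_0$ are $O^*(\delta)$ in $C^0(U)$.

The forms $\Omega_{1/t}$ are holomorphic, so the same bound holds for the derivatives of $\Omega_{1/t}-\Omega_0$ on compact sets. The metrics $g_{1/t}$ are Ricci-flat K\"ahler metrics on $U$ that are uniformly equivalent to $g_0$. By the local Calabi estimates (apply \cite{SW} to a stationary flow), they are bounded in every $C^\ell$ on compact sets. Interpolating between $C^0$ and a high $C^\ell$ norm gives the stated rate for every $\alpha<1/(r_\Sigma+1)$.
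\end{proof}

\begin{proof}[Proof of Corollary B]
Let $\mathfrak N\subset\mathfrak M$ be the locus of sheaves whose set-theoretic support is $\Sigma\times\{0\}$. For our sheaves, this condition means being annihilated by a fixed power of the ideal of that curve. By coprimality, every semistable sheaf with this support is stable. So $\mathfrak N$ is closed in Simpson's moduli space, and is proper over $\C$. Its fibre over $1/t$ is the Hitchin fibre with spectral curve $m\cdot(t\Sigma)$, and its fibre over $0$ is the nilpotent cone.

Thus the $\E_t$ subconverge in $\mathfrak M$ to a point of the nilpotent cone. A ray is the restriction of an algebraic section of $\mathfrak N$ over $\C^*$. By properness that section extends over $0$, so a ray converges.

Lift the real vector field $\partial/\partial\,\mathrm{Re}\,\epsilon$ to a smooth vector field on $\mathfrak M$. For large $t$, its flow embeds any given relatively compact open subset of $\mathfrak M_0$ in $\mathfrak M_{1/t}$. By Theorem B, the pullbacks of the complex structure, of $g$ and of $\Omega$ converge smoothly, and these tensors determine the hyper-K\"ahler structure. As $g_0$ is complete, this is pointed Cheeger-Gromov convergence.
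\end{proof}

\end{document}
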